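\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Coloring Cayley graphs generated by Hamming balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that a Cayley graph generated by a Hamming ball of radius $t$, over any abelian group, is either 3-colorable by a character or has chromatic number greater than $t/4$. The bound is independent of the group and of the dimension. Earlier topological bounds of this kind deteriorate with the modulus and need it to be a prime or a prime power. The proof rests on a coincidence theorem for Lipschitz maps on Hamming space that is sharp up to a constant factor. It follows that Bohr--Hamming balls of large radius cannot separate Bohr recurrence from topological recurrence, and that every abelian topological group generated by small subgroups is extremely amenable. It also follows that the discrepancy of non-additive set functions is bounded independently of the size of the ground set, for any number of colors.
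\end{abstract}
\maketitle

\section{Introduction}

Let $Z$ be an abelian group and let $S\subset Z$. We write $\chi(Z,S)$ for the chromatic number of the Cayley graph joining $x$ to $x+s$ for all $x\in Z$ and $s\in S$, with $\chi(Z,S)=\infty$ if $0\in S$. The basic way to color this graph is to find a character $Z\to\RR/\ZZ$ that sends $S$ into $[1/3,2/3]$, and to pull back the partition of the circle into thirds. Katznelson \cite{katznelson} asked, for $Z=\ZZ$, whether a finite chromatic number can always be explained by finitely many characters. For $k$ random generators in a group of order $N$ there is a clean dichotomy. Tung \cite{tung}, extending work of Alon \cite{alon}, showed that with high probability one character suffices when $k\le c\log N$, while Hoffman's eigenvalue bound makes the chromatic number unbounded once $k/\log N\to\infty$.

This paper proves a dichotomy of the same kind for Hamming balls, the standard family of sparse generating sets for which eigenvalues say almost nothing. Let $\cH$ be a nonempty family of subgroups of $Z$, and let $\langle\cH\rangle$ be the subgroup that they generate. For $z\in Z$ and an integer $t\ge0$, put
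$$
B_\cH(z,t)\coloneqq\{z+h_1+\dots+h_t:\text{ each $h_i$ lies in some member of $\cH$}\}.
$$
If $Z$ is a direct product and $\cH$ consists of its factors, this is the usual Hamming ball, which we denote by $B(z,t)$.

\begin{theorem}\label{thm:main}
Let $Z$ be an abelian group, $\cH$ a nonempty family of subgroups, $z\in Z$ and $t\ge0$. If $z\notin\langle\cH\rangle$, then a character gives a proper $3$-coloring for $B_\cH(z,t)$. If $z\in\langle\cH\rangle$, then
$$
\chi\bigl(Z,B_\cH(z,t)\bigr)>t/4 .
$$
\end{theorem}

The content is the second statement, and in particular its uniformity. For example, let $\one=(1,\dots,1)$. For every modulus $m\ge2$, every $t\ge1$ and every $n\ge6t^2$,
\begin{equation}\label{eq:example}
t/4<\chi\bigl(\ZZ_m^n,B(\one,t)\bigr)\le36t^2 .
\end{equation}
For fixed $m$ and $t$ these graphs have degree polylogarithmic in their order and independence ratio at least $1/3-o(1)$, so no bound that passes through the independence number can prove the first inequality. The upper bound and the independent sets are given in Appendix~\ref{sec:upper}.

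Theorem~\ref{thm:main} follows from a statement about Lipschitz maps. Here $\ZZ^n$ carries the Hamming metric, so a coordinate may be changed by any amount at unit cost.

\begin{restatable}[Coincidence]{theorem}{coin}\label{thm:coin}
Let $E$ be a real normed space of dimension $r\ge1$, and let $F:\ZZ^n\to E$ be $1$-Lipschitz. For every integer $\ell\ge1$ and every $\eps>0$ there is $x\in\ZZ^n$ such that
$$
\|F(x+v\one)-F(x)\|\le(3\ell+1)r+\eps\qquad\text{for all integers }0\le v\le\ell .
$$
\end{restatable}

The linear dependence on $r$ cannot be improved. Indeed, the map to $\ell_1^r$ that records the parities of the first $r$ coordinates is $1$-Lipschitz and has $\|F(x+\one)-F(x)\|=r$ everywhere.

Let us compare these results with earlier work. For $m=2$, the lower bound in \eqref{eq:example} comes from Lov\'asz's theorem on Kneser graphs \cite{lovasz}. K\v r\'i\v z \cite{kriz} used this to separate topological from measurable recurrence. Liu, Wu, Yang and Zhang \cite{lwyz} recently treated odd prime moduli, answering a question of Griesmer. They use an equivariant Borsuk--Ulam argument, and their bound deteriorates with the prime. Farah and Solecki \cite{farahsolecki} and Sabok \cite{sabok} proved closely related Ramsey-type statements for submeasures, by topological methods.

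There are two obstacles to a uniform bound. First, the Borsuk--Ulam theorem for a cyclic group weakens as the group grows, and the form needed here is false when the order is not a prime power \cite{connerfloyd}. Second, one cannot simply treat $\ZZ_6^n$ as the product of $\ZZ_2^n$ and $\ZZ_3^n$, because a product of two graphs of large chromatic number can have bounded chromatic number. This was shown by Raanes \cite{raanes}; see \cite{zeiss} for a correction.

We give four applications. The first concerns sumsets, for which it yields a sharp threshold in the random model. Write $\Sigma_tA$ for the set of sums of exactly $t$ elements of $A$, with repetition allowed.

\begin{restatable}[Sumsets]{corollary}{sumsets}\label{cor:sumsets}
Let $m\ge2$ and $t\ge1$. If $mZ=0$ and $A\subset Z$ is nonempty, then either $\chi(Z,\Sigma_tA)\le3$ or $\chi(Z,\Sigma_tA)>t/(4m)$. If $m$ is fixed, $m\nmid t$, and $A$ consists of $k$ independent uniform elements of $Z=\ZZ_m^n$, then with high probability the first alternative holds when $n-k\to\infty$, and the second holds when $k-n\to\infty$.
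\end{restatable}

The second concerns the Bohr--Hamming balls that Griesmer \cite{griesmer} used to separate Bohr denseness from measurable recurrence. They cannot play the same role in Katznelson's question, however the dimension, the width and the center are chosen.

\begin{restatable}[Bohr--Hamming balls]{corollary}{bohr}\label{cor:bohr}
Let $\alpha\in\TT^n$ have dense multiples, and let $y\in\TT^n$ and $\delta>0$. Let $S$ be the set of nonzero integers $s$ such that $\|s\alpha_j-y_j\|_\TT<\delta$ for all but at most $t$ indices $j$. Then $\chi(\ZZ,S)>t/4$.
\end{restatable}

The third concerns a companion of Katznelson's question. A topological group is \emph{extremely amenable} if each of its continuous actions on a nonempty compact Hausdorff space has a fixed point. Glasner \cite{glasner} and Pestov \cite{pestov} asked whether an abelian group with no nontrivial continuous character must be extremely amenable. A standard reason for having no such character is the \emph{small subgroup generating property} \cite{ds}: for every neighborhood $V$ of $0$, the subgroups contained in $V$ generate a dense subgroup. For these groups the answer is positive.

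\begin{restatable}[Fixed points]{theorem}{fixed}\label{thm:fixed}
Every abelian topological group with the small subgroup generating property is extremely amenable. In particular, an abelian topological group of finite exponent is extremely amenable if it has no nontrivial continuous character.
\end{restatable}

This contains the theorems of \cite{glasner,farahsolecki,sabok} on abelian $L_0$ groups. In those groups, the functions supported on a set of small submeasure form a small subgroup.

The fourth concerns discrepancy. Call a set function \emph{$1$-Lipschitz} if adding an element changes its value by at most $1$. Hollender, Manurangsi, Meka and Suksompong \cite{hmms} and Dupr\'e la Tour and Fujii \cite{df} showed that a finite set can be split into $q$ parts on which each of $r$ such functions is constant up to $O(\sqrt{r\log(rq)})$. Their results cover $q=2$ and prime powers $q$, respectively. To our knowledge, no bound independent of the size of the set was known for other $q$.

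\begin{restatable}[Discrepancy]{corollary}{disc}\label{cor:disc}
Let $f_1,\dots,f_r$ be $1$-Lipschitz functions on the subsets of $\{1,\dots,n\}$. For every $q\ge2$ there is a partition of $\{1,\dots,n\}$ into possibly empty sets $P_0,\dots,P_{q-1}$ such that $|f_i(P_v)-f_i(P_w)|\le6qr$ for all $i,v,w$.
\end{restatable}

We have not tried to optimize the constants, and two gaps remain. For $m=2$, the result of \cite{hmms} shows that the upper bound in \eqref{eq:example} is correct up to a logarithm, and we do not know whether this holds for every $m$. We also do not settle the question left open in \cite{tung}, of whether the number of uniformly random generators that can be colored with $\chi$ colors is closer to $\chi\log N$ or to $\chi^2\log N$. The method below gives nothing for that problem.

\subsection{Outline of the proof}\label{sec:outline}

Translation by $\one$ has infinite order, so there is no finite symmetry to which a Borsuk--Ulam theorem could be applied. We create one by working with cyclic sequences $(x_\tau)_{\tau\in\ZZ_p}$ in $\ZZ^n$, where $p$ is a prime much larger than $n$. The group $\ZZ_p$ acts on these sequences by rotating the time $\tau$. We would like $x_{\tau+1}=x_\tau+\one$, and we call a failure of this equation in one coordinate at one time a \emph{break}. Every coordinate must break at least once. However, these $n$ breaks are negligible when averaged over $p$ steps.

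Making $F(x_\tau)$ independent of $\tau$ amounts to $D=r(p-1)$ real equations. By Dold's theorem, they can be solved in an equivariant family of sequences with $D$ parameters. The issue is the cost of a parameter. In the usual construction, modeled on Alon's necklace splitting theorem \cite{necklace}, a parameter moves a cut between two coordinates. The coordinate at the cut is then undetermined at \emph{all} times, and the total error is of order $n/p+rp$. No choice of $p$ makes this smaller than $\sqrt{nr}$.

The new point is that a parameter can be made local in time. We view a sequence as an $n\times p$ array and build it from $D+1$ layers, each overwriting the earlier ones. A parameter controls the length of one layer, which grows one entry at a time. It costs two breaks and one undetermined entry \emph{in total}. The total error is therefore $O(n+rp)$, and at a typical time it is $O(r)$. The prime disappears from the final bound.

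Treating the wrap-around modulo an auxiliary prime as an error goes back to \cite{farahsolecki,sabok}. Extending $F$ by independent random rounding follows \cite{hmms,df}.

\subsection{Notation and conventions}

We write $\ZZ_m=\ZZ/m\ZZ$, $\TT=\RR/\ZZ$ and $e(x)=e^{2\pi ix}$, and $\|\cdot\|_\TT$ is the distance to the nearest integer. A character is a homomorphism to $\TT$. The Hamming distance $d(x,y)$ is the number of coordinates in which $x$ and $y$ differ. A coloring $c$ is \emph{proper for $S$} if $c(x+s)\ne c(x)$ for all $x$ and all $s\in S$. For $\tau\in\ZZ_p$, we denote by $[\tau]$ its representative in $\{0,\dots,p-1\}$. Topological group actions are jointly continuous.

\section{Reduction to Lipschitz maps}

We first deduce the main theorem from Theorem~\ref{thm:coin}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $z\notin\langle\cH\rangle$. The image of $z$ generates a nontrivial cyclic subgroup of $Z/\langle\cH\rangle$. This subgroup has a character taking $z$ into $[1/3,1/2]$: use the value $\lfloor m/2\rfloor/m$ if its order is $m$, and $1/2$ if it is infinite. Since $\TT$ is divisible, we obtain a character $\theta$ of $Z$ that vanishes on $\langle\cH\rangle$ and has $\theta(z)\in[1/3,1/2]$. Color $x$ by which of $[0,1/3)$, $[1/3,2/3)$ and $[2/3,1)$ contains $\theta(x)$. If $x$ and $y$ have the same color then $\|\theta(y-x)\|_\TT<1/3$. As $\theta$ is constant on $B_\cH(z,t)$, this coloring is proper.

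Now suppose that $z=z_1+\dots+z_n$, where each $z_j$ lies in a member of $\cH$. Let $c$ be an $r$-coloring that is proper for $B_\cH(z,t)$. Define
$$
\phi:\ZZ^n\to Z,\qquad\phi(x)=x_1z_1+\dots+x_nz_n .
$$
The members of $\cH$ are subgroups, so $\phi$ maps $B(\one,t)$ into $B_\cH(z,t)$. Hence $c\circ\phi$ is proper for $B(\one,t)$. Let $A_1,\dots,A_{r'}$ be its nonempty color classes, so that $r'\le r$, and put
$$
F(x)=\bigl(d(x,A_1),\dots,d(x,A_{r'})\bigr)\in\ell_\infty^{r'} .
$$
This map is $1$-Lipschitz and has integer coordinates. Theorem~\ref{thm:coin}, with $\ell=1$ and $\eps=1/2$, gives $x$ with $\|F(x+\one)-F(x)\|_\infty\le4r$. If $x\in A_i$, then some $y\in A_i$ satisfies $d(y,x+\one)\le4r$. Thus $x$ and $y$ have the same color and $y-x\in B(\one,4r)$, which forces $t<4r$.
\end{proof}

\section{Lipschitz maps}

This section proves Theorem~\ref{thm:coin}. Fix $F:\ZZ^n\to E$ as in the theorem, fix a prime $p$, and put $D\coloneqq r(p-1)$.

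A \emph{cell} is a pair $(j,\tau)\in\{1,\dots,n\}\times\ZZ_p$. We call $j$ its row and $\tau$ its time. For $a\in\ZZ_p$, the function
$$
\rk_a(j,\tau)\coloneqq(j-1)p+[\tau-a]
$$
is a bijection from the cells to $\{0,\dots,np-1\}$. It lists the rows in order and starts each row at time $a$.

A \emph{layer} is a pair $(h,a)$ with $h\in\{0,\dots,np\}$ and $a\in\ZZ_p$. It \emph{covers} the cells $(j,\tau)$ with $\rk_a(j,\tau)<h$, and it \emph{writes} the integer $[\tau-a]$ in each of them. A \emph{stack} is a sequence of layers
$$
\sigma=\bigl((h_0,a_0),\dots,(h_D,a_D)\bigr)\qquad\text{with}\qquad\max_ih_i=np .
$$
Every cell is covered by some layer of a stack. Define $X^\sigma_\tau\in\ZZ^n$ by letting its $j$th coordinate be the integer written in $(j,\tau)$ by the last layer that covers this cell.

Two properties are immediate from the definitions. If $h_i=0$, then $X^\sigma$ does not depend on $a_i$. If $\sigma+1$ denotes the stack obtained by adding $1$ to every $a_i$, then
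\begin{equation}\label{eq:equiv}
X^{\sigma+1}_{\tau+1}=X^\sigma_\tau .
\end{equation}
The next lemma shows that $X^\sigma$ is close to an orbit of translation by $\one$.

\begin{lemma}[Break count]\label{lem:breaks}
Every stack $\sigma$ satisfies
$$
\sum_{\tau\in\ZZ_p}d\bigl(X^\sigma_{\tau+1},X^\sigma_\tau+\one\bigr)\le n+2D .
$$
\end{lemma}
\begin{proof}
Say that layer $i$ \emph{ends in row $j$} if $(j-1)p<h_i<jp$. A layer ends in at most one row, and a layer with $h_i=np$ ends in none. So if $k_j$ layers end in row $j$, then $\sum_jk_j\le D$.

Fix a row $j$. A layer that does not end in this row covers all of it or none of it. Let $i^*$ be the last layer that covers all of it. A layer $i$ that ends in row $j$ covers exactly those times with $[\tau-a_i]<e_i$, where $e_i\coloneqq h_i-(j-1)p$. Call $\tau$ \emph{exceptional} if $\tau+1=a_{i^*}$, or if $\tau+1\in\{a_i,a_i+e_i\}$ for some layer $i$ that ends in row $j$. There are at most $1+2k_j$ exceptional times.

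Suppose that $\tau$ is not exceptional. For each layer $i$ ending in row $j$, we have $[\tau+1-a_i]=[\tau-a_i]+1$, and this number is not $e_i$. Hence $(j,\tau)$ and $(j,\tau+1)$ are covered by the same layers. The last of these, say layer $i$, is either $i^*$ or a layer ending in row $j$. In both cases $\tau+1\ne a_i$, so the entry of $(j,\tau+1)$ exceeds that of $(j,\tau)$ by $1$. Thus row $j$ contributes at most $1+2k_j$ to the sum. Summing over $j$ proves the lemma.
\end{proof}

We now let the lengths of the layers vary continuously. Let $K$ be the join of $D+1$ copies of the discrete set $\ZZ_p$. A point $\omega\in K$ consists of weights $\lambda_0,\dots,\lambda_D\ge0$ with sum $1$, together with $a_0,\dots,a_D\in\ZZ_p$, where $a_i$ is disregarded if $\lambda_i=0$. The group $\ZZ_p$ acts on $K$ by adding the same element to every $a_i$. Given $\omega$, put
$$
\eta_i\coloneqq np\,\frac{\lambda_i}{\max_{i'}\lambda_{i'}}\in[0,np].
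$$
A \emph{rounding} of $\omega$ is a stack $((h_i,a_i))_{i}$ with $h_i\in\{\lfloor\eta_i\rfloor,\lceil\eta_i\rceil\}$ for every $i$. Any such choice of the $h_i$ is a stack, since $\max_i\eta_i=np$.

\begin{lemma}[Rounding]\label{lem:rounding}
For every $\omega\in K$ there are integers $u_\tau\ge0$ with $\sum_\tau u_\tau\le D$ such that $d(X^\sigma_\tau,X^{\sigma'}_\tau)\le u_\tau$ for all $\tau$ and all roundings $\sigma,\sigma'$ of $\omega$.
\end{lemma}
\begin{proof}
For each $i$ with $\eta_i\notin\ZZ$, mark the cell on which $\rk_{a_i}$ equals $\lfloor\eta_i\rfloor$. This is the only cell whose coverage by layer $i$ depends on the rounding. Some $\eta_i$ equals $np$, so at most $D$ cells are marked. An unmarked cell is covered by the same layers in every rounding, and so it always has the same entry. Take $u_\tau$ to be the number of marked cells with time $\tau$.
\end{proof}

The only topological input is the following case of Dold's theorem \cite{dold}; see also \cite[Chapter 6]{matousek}.

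\begin{theorem}[Dold]\label{thm:dold}
Let $p$ be prime, and let $\ZZ_p$ act linearly on a real vector space $W$ of dimension $D$ with no nonzero fixed vector. Then every continuous equivariant map from the join of $D+1$ copies of $\ZZ_p$ to $W$ has a zero.
\end{theorem}

\begin{proposition}[Balanced stack]\label{prop:balanced}
There are a stack $\sigma$, a vector $w\in E$, and integers $u_\tau\ge0$ with $\sum_\tau u_\tau\le D$, such that $\|F(X^\sigma_\tau)-w\|\le u_\tau$ for every $\tau\in\ZZ_p$.
\end{proposition}
\begin{proof}
Given $\omega\in K$, choose a random rounding $\sigma'$ by rounding the $\eta_i$ independently, with $\EE h_i=\eta_i$. Define
$$
\Psi_\tau(\omega)\coloneqq\EE F\bigl(X^{\sigma'}_\tau\bigr)=\sum_h\prod_{i=0}^D\max\bigl(0,1-|\eta_i-h_i|\bigr)\,F\bigl(X^{(h,a)}_\tau\bigr),
$$
where $h$ ranges over the vectors in $\{0,\dots,np\}^{D+1}$ with maximum $np$. If $\lambda_i=0$, then only terms with $h_i=0$ contribute, and these do not depend on $a_i$. So $\Psi_\tau$ is well defined on $K$. The formula shows that it is continuous on each of the finitely many closed simplices obtained by fixing $(a_0,\dots,a_D)$. Hence it is continuous on $K$.

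Let $W$ be the space of tuples $(w_\tau)_{\tau\in\ZZ_p}$ of vectors in $E$ with $\sum_\tau w_\tau=0$. Let $\ZZ_p$ act on it by cyclic shifts. Then $\dim W=r(p-1)=D$, and $W$ has no nonzero fixed vector. By \eqref{eq:equiv} we have $\Psi_{\tau+1}(\omega+1)=\Psi_\tau(\omega)$, so the map
$$
\omega\longmapsto\Bigl(\Psi_\tau(\omega)-\frac1p\sum_{\tau'\in\ZZ_p}\Psi_{\tau'}(\omega)\Bigr)_{\tau\in\ZZ_p}
$$
from $K$ to $W$ is equivariant. By Theorem~\ref{thm:dold}, there is $\omega$ for which all the $\Psi_\tau(\omega)$ equal one vector $w$.

Let $\sigma$ be any rounding of this $\omega$, and take $u_\tau$ from Lemma~\ref{lem:rounding}. Since $F$ is $1$-Lipschitz,
$$
\|F(X^\sigma_\tau)-w\|\le\EE\bigl\|F(X^\sigma_\tau)-F(X^{\sigma'}_\tau)\bigr\|\le u_\tau .\qedhere
$$
\end{proof}

It remains to choose a time at which the errors are no larger than average.

\coin*
\begin{proof}
Take a prime $p>\ell n/\eps$, and let $\sigma$, $w$ and $u_\tau$ be given by Proposition~\ref{prop:balanced}. Write $x_\tau=X^\sigma_\tau$ and $b_\tau=d(x_{\tau+1},x_\tau+\one)$, and set
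$$
R_\tau\coloneqq\sum_{i=0}^{\ell-1}b_{\tau+i}+\sum_{i=0}^{\ell}u_{\tau+i}.
$$
Let $1\le v\le\ell$. The Hamming metric is translation invariant, so
$$
d(x_\tau+v\one,x_{\tau+v})\le b_\tau+\dots+b_{\tau+v-1}.
$$
Therefore
\begin{align*}
\|F(x_\tau+v\one)-F(x_\tau)\|&\le d(x_\tau+v\one,x_{\tau+v})+\|F(x_{\tau+v})-w\|+\|w-F(x_\tau)\|\\
&\le b_\tau+\dots+b_{\tau+v-1}+u_{\tau+v}+u_\tau\le R_\tau .
\end{align*}
By Lemma~\ref{lem:breaks} and the bound $\sum_\tau u_\tau\le D$,
$$
\frac1p\sum_{\tau\in\ZZ_p}R_\tau\le\frac{\ell(n+2D)+(\ell+1)D}{p}\le(3\ell+1)r+\frac{\ell n}{p}<(3\ell+1)r+\eps .
$$
Take $x=x_\tau$ for a time $\tau$ that minimizes $R_\tau$.
\end{proof}

\begin{remark}
The Hamming metric is used in an essential way, because a break may change a coordinate by as much as $p$. This is why $\cH$ must consist of subgroups. If only the changes $\pm1$ were allowed at unit cost, then $F(x)=x_1+\dots+x_n$ would be $1$-Lipschitz with $F(x+\one)-F(x)=n$ everywhere.
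\end{remark}

\section{Applications}

This section proves the four consequences stated in the introduction.

\sumsets*
\begin{proof}
Fix $a_0\in A$, and put $z=ta_0$ and $\cH=\{\langle a-a_0\rangle:a\in A\}$. Then $\Sigma_tA\subset B_\cH(z,t)$. If $z\notin\langle\cH\rangle$, Theorem~\ref{thm:main} therefore gives $\chi(Z,\Sigma_tA)\le3$.

Suppose instead that $z\in\langle\cH\rangle$, and let $t'=\lfloor t/m\rfloor$. An element of $B_\cH(z,t')$ has the form
$$
ta_0+\sum_{i=1}^{t'}e_i(a_i-a_0)=\sum_{i=1}^{t'}e_ia_i+\Bigl(t-\sum_{i=1}^{t'}e_i\Bigr)a_0
$$
with $a_i\in A$ and $0\le e_i<m$. Since $\sum_ie_i\le t$, it lies in $\Sigma_tA$. By Theorem~\ref{thm:main} and integrality, $4\chi(Z,\Sigma_tA)\ge t'+1>t/m$.

Now let $A$ be random. If $n-k\to\infty$, then with high probability the $k$ elements are linearly independent modulo every prime dividing $m$. In that case some homomorphism $Z\to\ZZ_m$ sends all of them to $1$. It vanishes on $\langle\cH\rangle$ and sends $z$ to $t\ne0$, so $z\notin\langle\cH\rangle$. If $k-n\to\infty$, take $a_0$ to be the first element. Its differences with the other $k-1$ elements are independent and uniform, so with high probability they generate $Z$. Then $z\in\langle\cH\rangle$.
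\end{proof}

The next application uses the fact that Theorem~\ref{thm:main} is uniform in the dimension and needs no torsion.

\bohr*
\begin{proof}
If $t\ge n$, then $S=\ZZ\setminus\{0\}$ and there is nothing to prove, so let $t<n$. The multiples of $\alpha$ visit every nonempty open subset of $\TT^n$ infinitely often. Since $\ZZ^n$ is countable, we may choose an injection $\psi:\ZZ^n\to\ZZ$ with
$$
\|\psi(x)\alpha_j-x_jy_j\|_\TT<\delta/2\qquad\text{for all $x$ and $j$.}
$$
Let $x'-x\in B(\one,t)$. Then $x'\ne x$, so $s=\psi(x')-\psi(x)$ is nonzero. For each of the at least $n-t$ indices $j$ with $x'_j-x_j=1$, we have $\|s\alpha_j-y_j\|_\TT<\delta$. Hence $s\in S$. So a coloring that is proper for $S$ pulls back under $\psi$ to one that is proper for $B(\one,t)$, and Theorem~\ref{thm:main} applies.
\end{proof}

For the fixed point theorem we prove a more precise statement. Let $G$ be an abelian topological group. For a neighborhood $V$ of $0$, let $G_V$ be the closure of the subgroup generated by all the subgroups contained in $V$. Put $G_*\coloneqq\bigcap_VG_V$.

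\begin{proposition}[Small subgroups act trivially]\label{prop:trivial}
If $G$ acts on a nonempty compact Hausdorff space $X$, then every $z\in G_*$ has a fixed point. If the action is minimal, then $G_*$ acts trivially.
\end{proposition}
\begin{proof}
Suppose that $z\in G_*$ has no fixed point. By joint continuity and the Hausdorff property, every $\xi\in X$ has an open neighborhood $O_\xi$ such that $(z+U_\xi)\cdot O_\xi$ is disjoint from $O_\xi$ for some neighborhood $U_\xi$ of $0$. By compactness there are an open cover $O_1,\dots,O_r$ of $X$ and a single neighborhood $U$ of $0$ such that $(z+U)\cdot O_i$ is disjoint from $O_i$ for every $i$. Fix $\xi_0\in X$, and color $g\in G$ by the least $i$ with $g\cdot\xi_0\in O_i$. This $r$-coloring is proper for $z+U$.

Choose a neighborhood $V$ of $0$ such that every sum of $4r+1$ elements of $V$ lies in $U$. Let $\cH$ be the family of subgroups contained in $V$. Since $z\in G_V$, there is $z'\in\langle\cH\rangle$ with $z'\in z+V$. Then $B_\cH(z',4r)\subset z+U$, so $\chi(G,B_\cH(z',4r))\le r$. This contradicts Theorem~\ref{thm:main}.

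Thus the set of points fixed by $z$ is nonempty. It is closed, and it is $G$-invariant because $G$ is abelian. If the action is minimal, it is therefore all of $X$.
\end{proof}

\fixed*
\begin{proof}
The small subgroup generating property says that $G_*=G$. Every nonempty compact $G$-space contains a minimal closed invariant set. By Proposition~\ref{prop:trivial}, every point of such a set is fixed by $G$.

Now suppose that $mG=0$ and that $G$ has no nontrivial continuous character. Given a neighborhood $V$ of $0$, choose an open neighborhood $V'$ of $0$ such that every sum of $m$ elements of $V'$ lies in $V$. Each element of $V'$ generates a subgroup contained in $V$, so $G_V$ contains $V'$ and is open. The quotient $G/G_V$ is then a discrete abelian group with no nontrivial character, and hence is trivial. So $G_*=G$, and the first statement applies.
\end{proof}

The last application uses the general value of $\ell$ in Theorem~\ref{thm:coin}.

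\disc*
\begin{proof}
For $x\in\ZZ^n$, let $P(x)=\{j:x_j\equiv0\pmod q\}$. The map
$$
F(x)=\bigl(f_1(P(x)),\dots,f_r(P(x))\bigr)\in\ell_\infty^r
$$
is $1$-Lipschitz. Apply Theorem~\ref{thm:coin} with $\ell=q-1$ and $\eps=1$ to obtain $x$, and set $P_v=P(x+v\one)$ for $0\le v<q$. These sets partition $\{1,\dots,n\}$, and
$$
|f_i(P_v)-f_i(P_0)|\le(3q-2)r+1\le3qr
$$
for all $i$ and $v$. The triangle inequality completes the proof.
\end{proof}

\appendix

\section{Colorings and independent sets}\label{sec:upper}

This appendix proves the statements accompanying \eqref{eq:example}. Neither argument is new in spirit. The coloring adapts the use of Hadamard matrices for generalized Kneser graphs in \cite{bck}, and the independent set adapts the example of K\v r\'i\v z \cite{kriz}.

\begin{proposition}[Upper bounds]
Let $m\ge2$ and $t\ge1$. If $n\ge6t^2$, then $\chi(\ZZ_m^n,B(\one,t))\le36t^2$. For fixed $m$ and $t$, the same graph has an independent set of density at least $1/3-o(1)$ as $n\to\infty$.
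\end{proposition}
\begin{proof}
Put $\theta=\lfloor m/2\rfloor/m\in[1/3,1/2]$ and $M=6t^2$. For $a\in\ZZ_M$, let
$$
g_a(x)=\sum_{j=1}^Me(\theta x_j+aj/M).
$$
Parseval's identity gives $\sum_a|g_a(x)|^2=M^2$, so $|g_a(x)|\ge\sqrt M$ for some $a$. Partition the nonzero complex numbers into six half-open sectors of angle $\pi/3$. Color $x$ by one such $a$, together with the sector containing $g_a(x)$. This uses at most $6M=36t^2$ colors.

Suppose that $y-x\in B(\one,t)$ and that $x$ received the index $a$. Then
$$
|g_a(y)-e(\theta)g_a(x)|\le2t\le\sqrt{2/3}\,|g_a(x)| .
$$
So the angle between $g_a(y)$ and $e(\theta)g_a(x)$ is at most $\arcsin\sqrt{2/3}<\pi/3$. The angle between $g_a(x)$ and $e(\theta)g_a(x)$ is at least $2\pi/3$. Hence $g_a(x)$ and $g_a(y)$ lie in different sectors, and the coloring is proper.

For the independent set, let $g(x)=\sum_{j=1}^ne(\theta x_j)$ and fix a small $\delta>0$. Let $C$ be a sector of angle $2\pi/3-2\delta$, and put
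$$
A=\{x:g(x)\in C,\ |g(x)|\ge2t/\sin\delta\}.
$$
If $x\in A$ and $y-x\in B(\one,t)$, then as above the angle between $g(x)$ and $g(y)$ is at least $2\pi/3-\delta$. So $y\notin A$, and $A$ is independent. By the central limit theorem, $|g(x)|\ge2t/\sin\delta$ for a $1-o(1)$ fraction of all $x$. Averaging over the rotations of $C$ gives a choice for which $A$ has density at least $(1/3-\delta/\pi)(1-o(1))$. Since $\delta$ was arbitrary, the claim follows.
\end{proof}

\end{document}
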